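\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Example}[theorem]{Example}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
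\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The complex $K$-theory of Hamiltonian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a Hamiltonian fibration with closed fibre $X$ over an arbitrary finite complex $B$, we describe the integral complex $K$-theory of its total space. The fundamental group of $\Ham(X)$ gives rise to finitely many classes in the Brauer group of $B$. When these vanish, the $K$-theory is that of $B\times X$; in general it is, at each prime, a sum of twisted $K$-theory groups of $B$. In particular, all Hamiltonian fibrations over $B$ split in $K$-theory if and only if $H^3(B;\bZ)$ is torsion-free. No connectivity assumption on $B$ forces such a splitting in integral cohomology or complex cobordism. The geometric input is the $K$-theoretic virtual class of Abouzaid, McLean and Smith, applied to families of chains of spheres. The homotopical input is a localisation theorem for free loop spaces, which we deduce from Heuts' Lie algebra model for $v_1$-periodic spaces.
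\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The rational Leray spectral sequence degenerates for smooth projective families \cite{Bl,De}, and for bundles associated to Hamiltonian actions of compact connected Lie groups \cite{Ki}. The same was proved for Hamiltonian fibrations over $S^2$ in \cite{LMP,Mc}, using the Seidel map \cite{Se}, and Lalonde and McDuff \cite{LM} asked whether it holds over every base. Global Kuranishi charts gave access to torsion. Abouzaid, McLean and Smith \cite{AMS1} split every complex-oriented theory over $S^2$, and Bai, Pomerleano and Xu \cite{BPX} split cohomology with field coefficients over stably rational varieties and certain other rationally connected bases. For a general base, good integral results have been confined to compact structure groups and to complex $K$-theory. There one has the Pittie--Steinberg theorem \cite{St}, the equivariant formality theorem of Harada and Landweber \cite{HL} and, in algebraic geometry, Panin's computation for twisted flag varieties \cite{Pa}. We use the $K$-theoretic Gromov--Witten theory of \cite{AMS2} to show that the full Hamiltonian group behaves in the same way.

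Let $(X,\omega)$ be a closed connected symplectic manifold, and let $P\to B$ be a bundle with fibre $X$ and structure group $\Ham(X,\omega)$ over a connected finite complex. There is an obstruction $w\in H^2(B;\pi_1\Ham(X,\omega))$ to lifting the structure group to its universal cover. Writing $\partial$ for the Bockstein of $\bZ\to\bQ\to\bQ/\bZ$, set
\[
\Br(P)=\{\partial(\chi_*w)\mid \chi\in\Hom(\pi_1\Ham(X,\omega),\bQ/\bZ)\}\ \subset\ H^3(B;\bZ)_{\mathrm{tors}}.
\]
This is a finite subgroup of the topological Brauer group of $B$. We say that $P$ \emph{splits in $K$-theory} if there is an isomorphism $K^*(P)\cong K^*(B\times X)$ of $K^*(B)$-modules which is compatible with restriction to a fibre.

\begin{theorem}\label{thm:main}
If $\Br(P)=0$, then $P$ splits in $K$-theory.
\end{theorem}

\begin{cor}\label{cor:iff}
All Hamiltonian fibrations over $B$ split in $K$-theory if and only if $H^3(B;\bZ)$ is torsion-free.
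\end{cor}

Torsion elsewhere in the homology of $B$, and torsion in $X$, play no role. When Brauer classes are present they account for the whole failure of splitting. Write $K^*(-,\alpha)$ for $K$-theory twisted by $\alpha$, and $K^*(-,\alpha;A)$ for its version with coefficients in a $\bZ/2$-graded group $A$.

\begin{theorem}\label{thm:twisted}
For every Hamiltonian fibration, the restriction map $\bigoplus_{\alpha\in\Br(P)}K^*(P,\alpha)\to K^*(X)$ is onto. For each prime $p$ there is a decomposition $K^*(X)_{(p)}\cong\bigoplus_{\alpha\in\Br(P)}A_\alpha$ and an isomorphism of $K^*(B)$-modules
\[
K^*(P)_{(p)}\ \cong\ \bigoplus_{\alpha\in\Br(P)}K^*(B,\alpha;A_\alpha).
\]
\end{theorem}

Applying the Chern character gives a positive answer to the rational question of \cite{LM}, see Corollary \ref{cor:rational}. The argument is organised as follows.
\begin{itemize}
\item In Section \ref{sec:loops} we study circle-equivariant $K$-homology of free loop spaces with local coefficients. Theorem \ref{thm:injective} gives a criterion for a local system on $B$ to have the property that its fibre injects into its homology. The criterion asks for a suitable equivariant local system on the free loop space $LB$.
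\item In Section \ref{sec:chains} we build such a system from nodal discs in $B$. Holomorphic curves enter only in Proposition \ref{prop:chains}, which is a family version of the degeneration argument of \cite{Mc,AMS1}.
\item In Section \ref{sec:splitting} we deduce the theorems, and show that their analogues in ordinary cohomology fail over arbitrarily highly connected bases.
\end{itemize}

Some of the ideas have well-known antecedents. The system on $LB$ stands in for Floer theory, which we never need to construct. Our localisation theorem is a height one relative of Goodwillie's theorem on periodic cyclic homology of loop spaces \cite{Go}. In positive characteristic it holds only after iterating the $p$-fold covering of loops, much as in Dwork's use of Frobenius to enlarge a radius of convergence, and we phrase it in the language of almost mathematics \cite{GR}. The treatment of $\pi_2(B)$ is modelled on the shift operators of equivariant quantum cohomology \cite{BMO}.

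\begin{remark}
The splittings are additive, and we do not claim that they are canonical. They cannot in general be multiplicative, as the odd Hirzebruch surface shows. We prove no splitting theorem at chromatic height greater than one.
\end{remark}

\begin{Example}
A smooth projective morphism with connected fibres over a simply connected complex variety $B$ is a Hamiltonian fibration \cite[Theorem 1.1]{LM}. If $H^3(B;\bZ)$ is torsion-free, its topological $K$-theory therefore splits integrally. This covers all smooth projective stably rational $B$, by \cite{AM}, and so settles the $K$-theory case of a question in \cite[Section 1.2]{BPX}. It also covers bases with few rational curves, such as smooth hypersurfaces of large degree and dimension at least two.
\end{Example}

\section{Background and coefficients}

All limits, colimits and group actions are understood in the homotopy coherent sense. Spaces written $Y$ or $B$ have base points.

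\subsection{Local systems}

A \emph{local system} $\cF$ on a space $S$ is a functor from $S$ to $KU$-modules, and $\Gamma(S;\cF)$ denotes its colimit. A fibration $P\to B$ gives a local system $\cH_P(b)=KU\wedge(P_b)_+$, with $\pi_*\Gamma(B;\cH_P)=K_*(P)$. A class $\alpha\in H^3(B;\bZ)$ gives a rank one system $KU^\alpha$, whose sections compute $K^*(B,\alpha)$ \cite{AS}.

\begin{lemma}\label{lem:diagonal}
Let $P$ be an $X$-bundle over a connected complex $B$. Suppose that some class in $K^0(P\times X)$ restricts, on one fibre $X\times X$, to the image of a Thom class of the graph of a diffeomorphism. Then $\cH_P$ is constant, and $P$ splits in $K$-theory.
\end{lemma}

\begin{proof}
The class defines a map from $\cH_P$ to the constant system $F(X_+,KU)$. At the given point this is an equivalence by Poincar\'e duality, so it is an equivalence everywhere. Now dualise and take sections.
\end{proof}

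\subsection{Circle actions}

Fix a prime $p$ and an integer $r\geq1$. An \emph{$S^1$-module} $N$ is a local system on $BS^1$, and we set
\[
h_*(N)=\pi_*(N_{hS^1}/p^r).
\]
This functor is exact and commutes with filtered colimits, and $h_*(KU\wedge-)$ inverts $K(1)$-local equivalences at $p$. Cap product with the tautological line bundle $q$ makes $h_*(N)$ a module over
\[
\Lambda=(\bZ/p^{2r})[[q-1]],
\]
in which every element is killed by a power of $q-1$. Call $e\in\Lambda$ \emph{regular} if it is non-zero modulo $p$. In that case $\Lambda/e$ is finite, so
\begin{equation}\label{eq:regular}
\text{a regular element divides both $(q-1)^m$ and $q^{p^m}-1$, for all large $m$.}
\end{equation}

We say that $N$ is \emph{divisible} if $q-1$ acts surjectively on $h_*(N)$. Every regular element then acts surjectively. Modules with trivial action are divisible. We use three standard facts.
\begin{enumerate}
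\item[(a)] If $N$ is induced from the subgroup $\mu_i\subset S^1$, then $q^i-1$ kills $h_*(N)$.
\item[(b)] By the Gysin sequence, $N$ is divisible exactly when $\pi_*(N/p^r)\to h_*(N)$ is injective.
\item[(c)] Let $V$ be a complex representation with $V^{S^1}=0$. The Thom isomorphism identifies $h_*(N)\to h_*(S^V\wedge N)$ with multiplication by the Euler class, which is regular. This map is therefore onto if $N$ is divisible.
\end{enumerate}

For an $S^1$-space or $S^1$-module, a superscript $(a)$ means that the action has been precomposed with $z\mapsto z^{p^a}$. Thus $N^{(1)}=[p]^*N$, where $[p]\colon BS^1\to BS^1$. The left and right adjoints of $[p]^*$ are denoted $[p]_!$ and $[p]_*$.

\begin{lemma}\label{lem:transfer}
There is a natural isomorphism $h_*(N^{(1)})\cong h_*(N)\otimes_{\Lambda,\,q\mapsto q^p}\Lambda$.
\end{lemma}

\begin{proof}
Let $\rho\colon N^{(1)}_{hS^1}\to N_{hS^1}$ be the projection, and send $y$ to $\sum_{i=0}^{p-1}\rho_*(q^{-i}y)\otimes q^i$. This is $\Lambda$-linear, and comes from a natural map between colimit-preserving functors to spectra. For $N$ induced from the trivial group it is an isomorphism, since the $p$ characters of $\mu_p$ form a basis of $K^0(B\mu_p;\bZ/p^r)$ and the odd group vanishes. Such modules generate under colimits.
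\end{proof}

\begin{lemma}\label{lem:divisible}
Divisible modules are closed under products and under $[p]_*$.
\end{lemma}

\begin{proof}
For products, apply (b): the injection $\prod\pi_*(N_i/p^r)\to\prod h_*(N_i)$ factors through $h_*(\prod N_i)$. Next, $(N/p^r)^{t\mu_p}$ is $p$-power torsion and is a module over the rational ring $KU^{t\mu_p}$, so it vanishes. Hence $[p]_*N$ and $[p]_!N$ agree modulo $p^r$. Finally $h_*([p]_!N)$ is $h_*(N)$ with $q$ acting as $q^p$, and $q^p-1$ is regular.
\end{proof}

\subsection{The weight filtration}

Let $\Phi$ be the Bousfield--Kuhn functor from pointed spaces to $K(1)$-local spectra. It preserves finite limits \cite{Bo,Ku}. For a $K(1)$-local spectrum $V$, write $\Sym^kV=L_{K(1)}(V^{\wedge k})_{h\Sigma_k}$.

\begin{theorem}[Heuts]\label{thm:heuts}
There is an integer $c$ with the following property. For $c$-connected pointed spaces $E$, there is a functorial sequence $0=W_0E\to W_1E\to\cdots$ of $K(1)$-local spectra, with $K(1)$-local colimit $L_{K(1)}\Sigma^\infty E$, and with natural equivalences $W_kE/W_{k-1}E\simeq\Sym^k\Phi E$.
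\end{theorem}

We explain how to read this off from \cite{He}, recalling that the telescopic and $K(1)$-localisations agree at height one. Heuts proves that $\Phi$ lifts to an equivalence between $v_1$-periodic spaces and spectral Lie algebras in $K(1)$-local spectra. Under this equivalence the stabilisation functor $L_{K(1)}\Sigma^\infty$ corresponds to derived indecomposables.

A sufficiently connected $E$ is joined to its $v_1$-periodic model by natural maps $E\to L_1^fE\leftarrow M_1^fE$. The first is $p$-localisation followed by nullification with respect to a type $2$ complex. The fibre of the second may be taken $2$-connected, and all but finitely many of its homotopy groups are rational, so it is $K(1)$-acyclic by \cite{AH}. Both maps are therefore $K(1)$-equivalences.

Give the Lie algebra $\Phi E$ the increasing filtration which is zero in degrees $\leq0$ and constant from degree $1$ onwards. Its associated graded is the trivial Lie algebra on $\Phi E$, placed in degree $1$. Derived indecomposables commute with passage to underlying and associated graded objects. By Koszul duality \cite{Ch}, they send the trivial Lie algebra on $V$ to $\bigoplus_{k\geq1}\Sym^kV$. This gives the filtration $W_\bullet$.

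\section{Localisation on free loop spaces}\label{sec:loops}

\subsection{Towers}

\begin{defn}
A \emph{tower} $N_\bullet$ is a sequence of $S^1$-modules $N_0,N_1,\dots$ with maps $N_a^{(1)}\to N_{a+1}$. Using Lemma \ref{lem:transfer}, we set
\[
\bh_*(N_\bullet)=\colim_a h_*(N_a),
\]
with transition maps $h_*(N_a)\to h_*(N_a^{(1)})\to h_*(N_{a+1})$, the first of which is $y\mapsto y\otimes1$.
\end{defn}

Write $q_a$ for the variable $q$ at level $a$, so that $q_{a+1}^p=q_a$. Then $\bh_*$ is an exact functor to modules over the union $R$ of the corresponding copies of $\Lambda$. Let $\fm\subset R$ be generated by the elements $q_a-1$. By \eqref{eq:regular}, $\fm^2=\fm$. The modules killed by $\fm$, which we call \emph{almost zero}, are therefore closed under subquotients, extensions and filtered colimits.

A tower is \emph{almost zero} if its $\bh_*$ is, and a map of towers is an \emph{almost equivalence} if its cofibre is almost zero. Almost zero towers are closed under colimits and retracts. The terms `almost injective' and `almost surjective' have the evident meaning.

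\begin{lemma}\label{lem:almost}
\begin{enumerate}
\item If $y\in\bh_*(N_\bullet)$ is killed by $e(q_a)$ for one regular $e$ and all large $a$, then $\fm y=0$.
\item Let $N$ have trivial action, and regard it as a tower with identity structure maps. If the image of $y\in h_*(N)$ from level zero is killed by $\fm$, then $y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $e(q_a)$ divides $q_{a-m}-1$ for a fixed $m$, by \eqref{eq:regular}. In (2), $\bh_*=h_*(N)\otimes_\Lambda R$, and the elements $1,q_1$ belong to a basis of $R$ over the level zero copy of $\Lambda$.
\end{proof}

The free loop space $LY$ carries the rotation action, which fixes the constant loop $*$ at the base point. It also carries a natural equivariant map
\[
\varphi\colon(LY)^{(1)}\to LY,\qquad\varphi(\ell)(z)=\ell(z^p).
\]
A \emph{tower of local systems} on $LY$ is a sequence of local systems $\cF_a$ on $(LY)_{hS^1}$ with maps $\cF_a^{(1)}\to\varphi^*\cF_{a+1}$. It gives towers $\cF_\bullet|_*$ and $\Gamma(LY;\cF_\bullet)$.

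\begin{defn}
A pointed space $Y$ has \emph{property} (L) if $\cF_\bullet|_*\to\Gamma(LY;\cF_\bullet)$ is an almost equivalence for every tower of local systems on $LY$. It has \emph{property} (L$_0$) if $N_\bullet\to LY_+\wedge N_\bullet$ is an almost equivalence for every tower $N_\bullet$.
\end{defn}

\subsection{Highly connected spaces}

\begin{prop}\label{prop:high}
Every $(c+1)$-connected space $Y$ has property \textup{(L)}.
\end{prop}

\begin{proof}
Let $\Gamma(LY,*;\cF_\bullet)$ denote the cofibre in question, and let $y\in h_*(\Gamma(LY,*;\cF_{a_0}))$. We first replace the coefficients by spaces.

For an integer $n$, let $E_a\to LY$ be the fibration whose fibres are the $c$-connected covers of $\Omega^\infty\Sigma^n\cF_a$, and let $F_a$ be its fibre over $*$. These are $c$-connected pointed $S^1$-spaces, and there are pointed equivariant maps $(E_a,F_a)^{(1)}\to(E_{a+1},F_{a+1})$. The counit of $(\Sigma^\infty,\Omega^\infty)$, extended $KU$-linearly, gives a map of towers
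\begin{equation}\label{eq:counit}
\Sigma^{-n}KU\wedge(E_\bullet/F_\bullet)\longrightarrow\Gamma(LY,*;\cF_\bullet).
\end{equation}
A spectrum is the colimit of the shifted suspension spectra of its spaces. So for large $n$, the class $y$ comes from the equivariant mod $p^r$ stable homotopy of $E_{a_0}/(LY\vee F_{a_0})$, where $LY$ is the zero section. The projection to $LY$ makes this space an equivariant stable summand of $E_{a_0}/F_{a_0}$. Hence $y$ is in the image of \eqref{eq:counit} for large $n$, which we now fix.

Put $C_{k,a}=W_kE_a/W_kF_a$. By functoriality of $W_k$, the modules $KU\wedge C_{k,a}$ form a tower for each $k$, and $y$ comes from one of these towers. By Lemma \ref{lem:almost}(1), it is enough to find a regular element, independent of $a$, which kills $h_*(KU\wedge C_{k,a})$.

Since $\Phi$ preserves finite limits, there is an equivariant cofibre sequence
\[
\Phi F_a\to\Phi E_a\to\Phi LY\simeq F(S^1_+,\Phi Y)\simeq S^1_+\wedge V,
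\]
where $V=\Sigma^{-1}\Phi Y$ has trivial action. So $C_{k,a}$ has a finite filtration whose quotients are, up to $K(1)$-localisation,
\[
\Sym^{j-i}(\Phi F_a)\wedge\big((S^1)^i_+\wedge V^{\wedge i}\big)_{h\Sigma_i},\qquad1\leq i\leq j\leq k.
\]
The product of the coordinates is a $\Sigma_i$-invariant, $S^1$-equivariant map $(S^1)^i\to S^1/\mu_i$. The displayed quotient is therefore induced from $\mu_i$. By (a), the element $\prod_{1\leq i\leq j\leq k}(q^i-1)$ has the required property.
\end{proof}

\subsection{Eilenberg--Mac Lane spaces}

The next proof rests on the same flatness as Khorami's universal coefficient theorem \cite{Kh}.

\begin{lemma}\label{lem:CP}
The space $A=\bC\bP^\infty$ has property \textup{(L$_0$)}.
\end{lemma}

\begin{proof}
The Pontryagin ring $K_0(A)$ is the ring of integer-valued polynomials in a variable $x$, and $\binom xi$ is dual to $(q-1)^i$ \cite{AHS}. Its reduction modulo $p^{2r}$ is the ring of locally constant functions $\bZ_p\to\bZ/p^{2r}$. Constant loops act on $LA$, commuting with rotation and with $\varphi$. Hence $H_a=h_*(LA_+\wedge N_a)$ and $H=\colim H_a$ are modules over this ring, that is, sheaves on $\bZ_p$. The map $H\to\bh_*(N_\bullet)$ is linear, its target being supported at $0$. We must show that its kernel is almost zero, and this can be checked on stalks.

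The identity of $BS^1=A$ defines a homotopy fixed point of $A$, and so of the group $LA$. Translation by this point acts on $H_a$ as
\[
\sum_i\binom xi(q_a-1)^i=q_a^{\,x}.
\]
On the other hand $(LA)^{hS^1}\simeq A$ is connected, so the translation acts as the identity. For $x\neq0$ the series $q^x-1$ is regular. By Lemma \ref{lem:almost}(1), the stalk of $H$ at any $x\neq0$ is almost zero.

Evaluation at $0$ is flat modulo $p^{2r}$. The bar spectral sequence therefore identifies the stalk of $H_a$ at $0$ with $h_*((LA/A)_+\wedge N_a)$. The pointed space $LA/A\simeq\Omega A$ is a circle, on which rotation acts trivially and $\varphi$ has degree $p$. Its reduced homology disappears in the colimit, so the stalk of $H$ at $0$ maps isomorphically to $\bh_*(N_\bullet)$.
\end{proof}

\begin{lemma}\label{lem:principal}
Let $A$ be a topological abelian group with property \textup{(L$_0$)}, and $Y'\to Y$ a principal $A$-bundle over a simply connected space. If $Y'$ has property \textup{(L)}, respectively \textup{(L$_0$)}, then so does $Y$.
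\end{lemma}

\begin{proof}
Since $LY$ is connected, it is the realisation of the \v Cech nerve $LY'\times(LA)^\bullet$. The restriction of this nerve to $*$ is $LA\times(LA)^\bullet$. Let $\cF_\bullet$ be a tower of local systems on $LY$, pulled back from a point in the second case. In simplicial degree $n$, consider
\[
(LA)^n_+\wedge\cF_\bullet|_*\longrightarrow LA_+\wedge(LA)^n_+\wedge\cF_\bullet|_*\longrightarrow\Gamma(LY';(LA)^n_+\wedge\cF_\bullet).
\]
The first map is an almost equivalence by the hypothesis on $A$, and the composite is one by the hypothesis on $Y'$. So the second map is an almost equivalence. The second maps form a simplicial map, whose realisation is $\cF_\bullet|_*\to\Gamma(LY;\cF_\bullet)$.
\end{proof}

\begin{theorem}\label{thm:localisation}
Every $2$-connected space $Y$ with finitely generated homotopy groups has property \textup{(L)}.
\end{theorem}

\begin{proof}
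Apply Lemma \ref{lem:principal} to the principal $K(\bZ,j)$-bundles $\mathrm{pt}\to K(\bZ,j+1)$ and $K(\bZ,j)\to K(\bZ/n,j)$, starting from Lemma \ref{lem:CP}. Since (L$_0$) is closed under products, $K(\pi,j)$ has (L$_0$) for all $j\geq2$ and all finitely generated $\pi$. The $(c+1)$-connected cover of $Y$ has (L) by Proposition \ref{prop:high}. It is joined to $Y$ by finitely many principal bundles with fibres of this form.
\end{proof}

\subsection{The second homotopy group}

Property (L) is not available once $\pi_2\neq0$. When $\pi_2$ is free, divisibility serves as a substitute. We identify $B$ with the constant loops in $LB$, and give local systems on $B$ the trivial circle action.

\begin{theorem}\label{thm:injective}
Let $B$ be a simply connected finite complex with $\pi_2(B)$ free, and $\cH$ a local system on $B$. Suppose there are a local system $\cF$ on $(LB)_{hS^1}$ and an equivariant map $\cH\to\cF|_B$ such that
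\begin{enumerate}
\item $\cF|_*$ is divisible, and
\item $h_*(\cH|_*)\to h_*(\cF|_*)$ is injective.
\end{enumerate}
Then $\pi_*(\cH|_*/p^r)\to\pi_*(\Gamma(B;\cH)/p^r)$ is injective.
\end{theorem}

\begin{proof}
\emph{Step 1: a tower.} Let $\rho\colon(LB)^{(1)}_{hS^1}\to(LB)_{hS^1}$ be the projection, and put
\[
\Psi=\rho_*\varphi^*,\qquad\cG=\prod_{n\geq0}\Psi^n\cF.
\]
Dropping the first factor gives a map $\cG\to\Psi\cG$. Its adjoint $\cG^{(1)}\to\varphi^*\cG$ makes the constant sequence $\cG$ into a tower of local systems. On the fibre over $*$, the functor $\Psi$ is $[p]_*$, so $\cG|_*$ is divisible by Lemma \ref{lem:divisible}.

On constant loops $\varphi$ is the identity, and $\cH^{(1)}=\cH$. The composites $\cH\to\Psi^n\cH\to\Psi^n\cF|_B$ therefore define a map of towers $\cH\to\cG|_B$. Projecting to the first factor and using (2), we see that
\begin{equation}\label{eq:inj}
\bh_*(\cH|_*)\to\bh_*(\cG|_*)\quad\text{is injective.}
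\end{equation}

\emph{Step 2: a homology theory.} Let $B\to BT=(\bC\bP^\infty)^d$ induce an isomorphism on $\pi_2$, and let $Y$ be its fibre. Theorem \ref{thm:localisation} applies to $Y$. For an $S^1$-space $S$ over $LBT$, map $S^{(a)}$ to $LBT$ by means of $\varphi^a$, and set
\[
N_a(S)=\Gamma\big(S^{(a)}\times_{LBT}LB;\ \cG\big).
\]
The map $\varphi$ makes this a tower, and $S\mapsto N_\bullet(S)$ preserves colimits. Abbreviate $\bh_*(N_\bullet(S))$ to $\bh_*[S]$, and similarly for pairs. For the base point we have $N_\bullet(*)=\Gamma(LY;\cG)$, so $\bh_*(\cG|_*)\to\bh_*[*]$ is almost bijective.

Let $V$ be a complex representation with $V^{S^1}=0$, and let its unit disc $D(V)$ map equivariantly to $LBT$. We claim that
\begin{equation}\label{eq:onto}
\bh_*[D(V)]\to\bh_*[D(V),S(V)]\quad\text{is almost surjective.}
\end{equation}
Indeed $(LBT)^{hS^1}\simeq BT$ is connected, so the map from $D(V)$ is equivariantly homotopic to the constant map at $*$. Thus \eqref{eq:onto} is induced by the map of towers $\Gamma(LY;\cG)\to\Gamma(LY;S^{V^{(\bullet)}}\wedge\cG)$. Applying property (L) to both sides, we may replace it by $\cG|_*\to S^{V^{(\bullet)}}\wedge\cG|_*$. This is onto on $h_*$ at every level, by (c).

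\emph{Step 3: cells.} Choose $n$ so that $B\to BT$ factors, as a pointed map, through $\Pi=(\bC\bP^n)^d$. Let $S^1$ act on each factor of $\Pi$ with weights $0,1,\dots,n$, taking the weight zero lines as base point. The equivariant tautological bundles give an equivariant map $\Pi\to BT\subset LBT$.

The space $\Pi$ is built from its base point by attaching finitely many discs $D(V)$ with $V^{S^1}=0$. If $\Pi''=\Pi'\cup D(V)$ is one such attachment, then \eqref{eq:onto} factors through $\bh_*[\Pi'']$. By the long exact sequence, $\bh_*[\Pi']\to\bh_*[\Pi'']$ is almost injective. Together with \eqref{eq:inj}, this shows that the composite
\begin{equation}\label{eq:composite}
\bh_*(\cH|_*)\to\bh_*(\cG|_*)\to\bh_*[*]\to\bh_*[\Pi]
\end{equation}
is almost injective.

Now suppose that $x\in\pi_*(\cH|_*/p^r)$ dies in $\Gamma(B;\cH)/p^r$. Constant loops give a pointed, non-equivariant map $B\to\Pi\times_{LBT}LB$, covered by $\cH\to\cG$. So $x$ dies in $\pi_*(N_0(\Pi)/p^r)$, and its image $y\in h_*(\cH|_*)$ lies in the kernel of \eqref{eq:composite}. By Lemma \ref{lem:almost}(2), $y=0$. The action on $\cH|_*$ is trivial, so $x=0$ by (b).
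\end{proof}

\section{Global Kuranishi charts for chains of spheres}\label{sec:chains}

\subsection{Families of chains}

For $t\in\bC^k$, let $C_t\subset(\bP^1)^{k+1}$ be given by the equations $z_i=t_iz_{i-1}$, for $1\leq i\leq k$. Explicitly, if $z_i=[x_i:y_i]$, the equations read $x_iy_{i-1}=t_ix_{i-1}y_i$. This is a chain of rational curves with one node for each vanishing $t_i$. It has two smooth marked points $\sigma_0=(0,\dots,0)$ and $\sigma_\infty=(\infty,\dots,\infty)$. The total space over $\bC^k$ is smooth, and is equivariant for the torus rotating the $z_i$. It is the usual family of expanded degenerations \cite{Li}.

Hermitian line bundles $L_0,\dots,L_k$ on a space $Z$, with sections $t_i$ of $\Hom(L_{i-1},L_i)$, define in the same way a \emph{family of chains} $C\to Z$ with sections $\sigma_0,\sigma_\infty$. Let $P\to B$ be a Hamiltonian fibration over a finite complex with base point $b_0$.

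\begin{prop}\label{prop:chains}
Let $C\to Z$ be a family of chains over a connected finite complex, and let $f\colon C\to B$ be a map. Suppose that $f$ equals $b_0$ along $\sigma_\infty$, and on one smooth fibre $C_{z_0}$. Then the local system $(f\sigma_0)^*\cH_P$ is constant.
\end{prop}

\subsection{The virtual class}

We recall what is needed from \cite{AMS2}. A global chart $(G,\cT,V,s)$ consists of a compact Lie group $G$, a $G$-manifold $\cT$ with finite stabilisers, and a $G$-bundle $V$ with an equivariant section $s$. Both $V$ and $T\cT-\mathfrak g$ are stably complex. The chart presents the space $s^{-1}(0)/G$, and its virtual class is the Euler class in $K^*_G(\cT,\cT\setminus s^{-1}(0))$.

A $G$-invariant map to an almost complex manifold $S$, proper on $s^{-1}(0)$, pushes this class forward to $K^*(S)$ \cite[Section 3.4]{AMS2}. The construction commutes with restriction to open subsets of $S$. Moduli spaces of stable maps to closed symplectic manifolds have such charts \cite[Section 4.4]{AMS2}. Where the moduli space is regular and has no automorphisms, the virtual class is a $K$-theory orientation of that manifold, as in \cite{AMS1}. We need the existence statement for a target which is only proper over a base.

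\begin{lemma}\label{lem:chart}
Let $\cX$ be a symplectic manifold with a tame almost complex structure, and $\pi\colon\cX\to U$ a proper map to a manifold. Suppose that every genus zero stable map in the class $\beta$ lies in a fibre of $\pi$. For any relatively compact open set $U'\subset U$, the space of two-pointed stable maps in class $\beta$ over $U'$ has a global chart, to which the evaluation maps extend.
\end{lemma}

\begin{proof}
Choose $U'\Subset U''\Subset U$, and carry out the construction of \cite[Sections 4.3--4.4]{AMS2} for maps with image in $\pi^{-1}(U'')$. That construction uses compactness of the target in three places: to approximate the symplectic form by a rational one, to bound the area of spheres from below, and to extract convergent subsequences when building domain metrics. Each holds here because $\pi^{-1}(U'')$ has compact closure.

It uses compactness of the moduli space to choose one space of perturbations achieving transversality, and to have finitely many orbit types when smoothing. We make these choices for the curves over $\overline{U'}$, which form a compact set by Gromov's theorem. The remaining steps are local near a given curve. Finally, restrict the thickening to the open set on which $\pi\circ\ev_1\in U'$.
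\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chains}]
Embed $Z$ in a product of complex projective spaces, so that the $L_i$ are pulled back from tautological bundles. Let $W$ be the total space of $\bigoplus_i\Hom(L_{i-1},L_i)$ over this product. The sections $t_i$ embed $Z$ in $W$, and $C$ is the restriction of a family of chains $\cC\to W$ with smooth quasi-projective total space.

Since $B$ is an absolute neighbourhood retract, $f$ extends over $\cC|_U$ for some open neighbourhood $U$ of $Z$. After shrinking $U$, the map $f\sigma_\infty$ is null-homotopic on $U$. Choose a ball $U_0\ni z_0$ over which the curves are smooth and $f$ is null-homotopic. Give $\cX=f^*P\to\cC|_U$ a smooth structure, and choose trivialisations
\[
\cX|_{U_0}\cong\cC|_{U_0}\times X,\qquad\cX_\infty:=\sigma_\infty^*\cX\cong U\times X.
\]

Shrinking $U_0$, choose a Hamiltonian connection which is trivial over $U_0$. Shrink $U$ again, and add a large multiple of a K\"ahler form on $\cC$ to the coupling form. This gives a symplectic form on $\cX$, taming an almost complex structure for which $\cX\to\cC$ is holomorphic \cite{MS}. Both can be taken to be products over $U_0$.

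Let $\beta=[C_{z_0}\times\mathrm{pt}]$. A stable map in this class projects to a curve of zero area in $W$, so it lies in a fibre of $\cX\to U$. Apply Lemma \ref{lem:chart} with $U'\supset Z$, shrinking $U_0$ to lie in $U'$. Add to the obstruction bundle the pullback under $\ev_2$ of the line bundle $\mathcal O(\cX_\infty)$, together with its canonical section. The new chart presents the curves whose second marked point lies on $\cX_\infty$.

After shrinking the thickening, $\ev_2$ takes values in a tubular neighbourhood of $\cX_\infty$, and so defines a map $\overline{\ev}_2$ to $X$. The pair $(\ev_1,\overline{\ev}_2)$ is proper on the zero locus. Pushing forward the virtual class, we obtain
\[
\delta\in K^0(\cX|_{U'}\times X).
\]

Over $U_0$, a curve in class $\beta$ has degree one over a fibre of $\cC$, and has zero area in the $X$-direction. It is therefore a constant section. Such curves are regular, transverse to $\cX_\infty$, and have no automorphisms, and $\ev_1$ identifies their moduli space with $\cX|_{U_0}$. So over $U_0$ the class $\delta$ is the image of a Thom class of the graph of a map $\cX|_{U_0}\to X$, which is a diffeomorphism on each copy of $X$. Restrict $\delta$ to $\sigma_0(Z)$ and apply Lemma \ref{lem:diagonal}.
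\end{proof}

\subsection{Nodal discs}

Let $D_t=C_t\cap\{|z_k|\leq1\}$. This is a disc, possibly with a chain of spheres attached at its centre. Consider the space of pairs $(t,f)$, where $t\in\bC^k$ and $f\colon D_t\to B$ is continuous, topologised by the Hausdorff distance between graphs. Let $\cD_k$ be its Borel construction for the torus $(S^1)^{k+1}$. Restriction to the boundary and evaluation at $\sigma_0$ give maps
\[
\mathrm{bd}\colon\cD_k\to(LB)_{hS^1},\qquad\ev\colon\cD_k\to B.
\]
For every $t$, the coordinate $z_k$ identifies a collar of $\partial D_t$ with a fixed annulus, so $\mathrm{bd}$ is a fibration. Setting $t_{k+1}=1$ and repeating the last circle defines a map $\cD_k\to\cD_{k+1}$ compatible with $\mathrm{bd}$ and $\ev$. Let $\cD$ be the colimit, and define a local system on $(LB)_{hS^1}$ by
\[
\cF(\ell)=\Gamma(\mathrm{bd}^{-1}(\ell);\ev^*\cH_P).
\]
The constant discs in $\cD_0$ give an equivariant map $\cH_P\to\cF|_B$.

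\begin{prop}\label{prop:system}
For all $p$ and $r$, the system $\cF$ satisfies hypotheses \textup{(1)} and \textup{(2)} of Theorem \ref{thm:injective}.
\end{prop}

\begin{proof}
Let $\cZ_k\subset\cD_k$ be the preimage of $BS^1=\{*\}_{hS^1}$. Extending by the constant map, we regard its points as maps $f\colon C_t\to B$ which equal $b_0$ where $|z_k|\geq1$. We have
\[
h_*(\cF|_*)=\colim_kK_*(\ev^*P|_{\cZ_k};\bZ/p^r),
\]
where $q$ acts through the line bundle $L_k$.

(1) If $|t_{k+1}|\leq1$, the projection $C_{(t,t_{k+1})}\to C_t$ takes $\{|z_{k+1}|\geq1\}$ into $\{|z_k|\geq1\}$. Composing $f$ with it gives a point of $\cZ_{k+1}$ with the same value of $\ev$. For $t_{k+1}=0$ the bundle $L_{k+1}$ is unconstrained, so we obtain a map $\cZ_k\times BS^1\to\cZ_{k+1}$. Taking $L_{k+1}=L_k$ and $t_{k+1}\in[0,1]$ shows that $\cZ_k\to\cZ_{k+1}$ factors through this map, up to a homotopy preserving $\ev$. On $K_*(\ev^*P|_{\cZ_k}\times BS^1;\bZ/p^r)$, the element $q-1$ from the second factor acts surjectively. Hence $\cF|_*$ is divisible.

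(2) A class in the kernel comes from some $y\in K_*(X\times\bC\bP^j;\bZ/p^r)$. It dies over a connected finite complex $Z\supset\bC\bP^j$ which maps to some $\cZ_k$. This gives a family of chains over $Z$, which over $\bC\bP^j$ consists of smooth curves with constant maps. By Proposition \ref{prop:chains}, $\ev^*\cH_P$ is constant on $Z$. A trivialisation, followed by the map $Z\to BS^1$, gives a composite
\[
K_*(X\times\bC\bP^j;\bZ/p^r)\to K_*(\ev^*P|_Z;\bZ/p^r)\cong K_*(X\times Z;\bZ/p^r)\to K_*(X\times BS^1;\bZ/p^r).
\]
This is an automorphism of the first group followed by the standard inclusion. It is injective, so $y=0$.
\end{proof}

\section{Splitting}\label{sec:splitting}

\subsection{Vanishing Brauer classes}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove that $K^*(P)\to K^*(X)$ is onto. It suffices to do this after extending $P$ over a larger finite complex.

A homomorphism $H_2(B;\bZ)\to\bQ/\bZ$ has zero Bockstein exactly when it vanishes on torsion. So $\Br(P)=0$ means that the classifying map kills the torsion subgroup under
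\[
H_2(B;\bZ)\to H_2(B\Ham(X,\omega);\bZ)=\pi_1\Ham(X,\omega).
\]
As $B\Ham(X,\omega)$ is simply connected, $P$ extends over the union of $B$ with the cone on its $1$-skeleton. This complex is simply connected, and its $H_2$ has the same torsion subgroup as before. The fibration then extends over $3$-cells attached along generators of that subgroup. We may thus assume that $B$ is simply connected and that $\pi_2(B)$ is free.

By Theorem \ref{thm:injective} and Proposition \ref{prop:system}, the map $K_*(X;\bZ/p^r)\to K_*(P;\bZ/p^r)$ is injective for all $p$ and $r$. Passing to colimits, the same holds with $\bQ/\bZ$ coefficients. For a finite complex $S$ we have $K_*(S;\bQ/\bZ)=\Hom(K^*(S),\bQ/\bZ)$. Hence $K^*(P)\to K^*(X)$ is onto.

Now $P\times X\to B$ is a Hamiltonian fibration with fibre $X\times X$, and $\Br(P\times X)\subset\Br(P)$. By what we have just proved, the class of the diagonal extends to $K^0(P\times X)$. Lemma \ref{lem:diagonal} completes the proof.
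\end{proof}

We shall use Serre's theorem \cite{Gr} that, on a finite complex, every torsion class $\alpha\in H^3(B;\bZ)$ is the Dixmier--Douady class of a $PU(n)$-bundle for some $n$.

\begin{proof}[Proof of Corollary \ref{cor:iff}]
One direction is Theorem \ref{thm:main}. Conversely, let $\alpha\neq0$ be torsion, and let $P$ be a $\bC\bP^{n-1}$-bundle with class $\alpha$. This is a Hamiltonian fibration, and the hyperplane class of the fibre transgresses to $\pm\alpha$. So $\mathcal O(1)$ does not extend to $K^0(P)$, since otherwise its first Chern class would extend.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Let $B'\to B$ be the fibre product of projective bundles representing generators of $\Br(P)$, and let $P'$ be the pullback of $P$. The generators vanish on $B'$, so $\Br(P')=0$. By Theorem \ref{thm:main}, $K^*(P')\to K^*(X)$ is onto.

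The products of powers of the twisted line bundles $\mathcal O(1)$ restrict to a basis of the $K$-theory of each fibre of $B'\to B$. They therefore identify $K^*(P')$ with a finite sum of groups $K^*(P,\alpha)$, for $\alpha\in\Br(P)$, compatibly with restriction to $X$. This proves the first statement.

Apply it to $P\times X$, and write the class of the diagonal as a sum of restrictions of twisted classes. Let $\mathcal K$ be the local system $b\mapsto F((P_b)_+,KU)_{(p)}$, with fibre $N$ at $b_0$. Using Poincar\'e duality on $X$, and that $\Br(P)$ is closed under negation, the twisted classes give a map
\[
g\colon\bigoplus_{\alpha\in\Br(P)}KU^\alpha\otimes N\longrightarrow\mathcal K
\]
whose components at $b_0$ add up to the identity. In particular $g$ is a split epimorphism at $b_0$.

The module $N$ is a finite sum of shifts of $KU_{(p)}$ and of modules $KU/p^k$. These have local endomorphism rings in the homotopy category. The additive category they generate is semisimple modulo its radical, so $g$ restricts at $b_0$ to an equivalence on some partial sum of these indecomposable summands. Write that partial sum as $\bigoplus_\alpha N_\alpha$. Then $\bigoplus_\alpha KU^\alpha\otimes N_\alpha\to\mathcal K$ is an equivalence of local systems. Take sections, and set $A_\alpha=\pi_{-*}N_\alpha$.
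\end{proof}

\begin{cor}\label{cor:rational}
The cokernel of $K^*(P)\to K^*(X)$ is killed by any integer $n$ such that every class in $\Br(P)$ comes from a $PU(n)$-bundle. The rational Serre spectral sequence of a Hamiltonian fibration with closed fibre over any connected CW complex degenerates.
\end{cor}

\begin{proof}
For each $\alpha\in\Br(P)$ there is a $(-\alpha)$-twisted vector bundle of rank $n$ on $B$. Multiplication by it maps $K^*(P,\alpha)$ to $K^*(P)$, and is multiplication by $n$ on the fibre. The first claim now follows from Theorem \ref{thm:twisted}. Such an $n>0$ exists, so the Chern character shows that $H_*(X;\bQ)\to H_*(P;\bQ)$ is injective over finite bases. It is then injective over all bases, and the Leray--Hirsch theorem applies.
\end{proof}

\subsection{Other coefficients}

Theorem \ref{thm:main} applies in particular over every $2$-connected base. The following example shows that this is a feature of $K$-theory.

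\begin{prop}\label{prop:quadric}
For every $m$ there is a Hamiltonian fibration over an $m$-connected finite complex for which restriction to the fibre is not onto in $H\bF_2$, in $H\bZ$, or in $MU$.
\end{prop}

\begin{proof}
Take $n\geq\max(m+1,2)$, and let $B$ be the smash product of $n$ copies of $\bR\bP^{2^n}$. Let $V$ be an oriented real bundle of large odd rank $2l+1$ representing the reduced class $\prod_i(\lambda_i-1)$, where the $\lambda_i$ are the tautological line bundles.

On the product of the projective spaces, $w(V)$ is a square times $\prod_v(1+v)$, where $v$ runs over the non-zero classes of degree one. By Dickson's formula, the only odd degree term of this product is $\prod_vv$, in degree $2^n-1$. Hence $w_{2^n-1}(V)\neq0$.

Let $P$ be the bundle of oriented $2$-planes in $V$. Its fibre $X$ is a complex quadric of dimension $2l-1$, on which $SO(2l+1)$ acts in a Hamiltonian way. Let $u=w_2$ of the tautological plane. The complement of that plane has rank $2l-1$, so the component of $w(V)/(1+u)$ in degree $2l+1$ vanishes:
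\[
\sum_{i=1}^lw_{2i+1}(V)\,u^{l-i}=0.
\]
The classes $1,u,\dots,u^{l-1}$ are non-zero on $X$. If $H^*(P;\bF_2)\to H^*(X;\bF_2)$ were onto, they would belong to a basis over $H^*(B;\bF_2)$, and every $w_{2i+1}(V)$ would vanish. This is a contradiction. Since $X$ has only even cells, the maps $MU^*(X)\to H^*(X;\bZ)\to H^*(X;\bF_2)$ are onto, and the other two cases follow.
\end{proof}

\end{document}
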